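# The one-arm probability under the triangle condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider critical bond percolation on an arbitrary translation-invariant lattice of finite range, and assume only that the triangle diagram is finite. We prove that $r^2$ times the probability of an arm to distance $r$ converges to a positive constant, and that the two-point function is asymptotic to the Green function of a Brownian motion. No pointwise estimate, lattice symmetry, small parameter or bound on the dimension is assumed. We also prove that the triangle diagram is infinite on every such lattice in dimension at most six.

## 1. Introduction

The triangle condition of Aizenman and Newman [AN] is the classical criterion for mean-field behavior in percolation. It determines the exponents that count vertices [AN, BA] or steps along open paths [KN1]. Exponents that measure Euclidean distance have required stronger input, usually a pointwise estimate on the two-point function. In this paper we show that no stronger input is needed.

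By a *lattice* we mean a connected graph on $\mathbb Z^d$, $d\ge2$, in which $x\sim y$ if and only if $y-x\in N$, where $N=-N$ is finite and $0\notin N$. Put $\tau(x)=\mathbf P_{p_c}(0\leftrightarrow x)$ and $\nabla=\tau*\tau*\tau$. The *triangle condition* is $\nabla(0)<\infty$. Let $Q_r=[-r,r]^d\cap\mathbb Z^d$.

**Theorem 1.** *If a lattice satisfies the triangle condition, then $d\ge7$, and the limit*
$$\lim_{r\to\infty}r^2\,\mathbf P_{p_c}(0\leftrightarrow\partial Q_r)$$
*exists and lies in $(0,\infty)$.*

The proof applies equally to the balls of any other norm. The earlier results are as follows.

- Kozma and Nachmias [KN2] proved that this probability has order $r^{-2}$. They assumed that $d>6$, that $\tau(x)\approx|x|^{2-d}$, and that the lattice is invariant under reflections and coordinate permutations. They remark that they were unable to work directly from the triangle condition.
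- Other proofs are given in [ASS, PS], again from the two-point estimate, and in [EGPS] for sufficiently spread-out lattices.
- Blanc-Renaudie and Hutchcroft [BH] proved the existence of the limit in the range of the lace expansion, or more generally under two-point asymptotics and a mixing hypothesis. Cabezas, Croydon, Fribergh and Kawamoto [CCFK], building on [CCHS2], proved it for Euclidean balls in the nearest-neighbor lattice with $d\ge11$.

Each of these sets of hypotheses implies the triangle condition.

### 1.1. The triangle condition and the two-point function

The lace expansion gives the triangle condition [HS, FH], and with more work the asymptotics of $\tau$ [HHS, Ha], for the nearest-neighbor lattice with $d\ge11$ and for sufficiently spread-out lattices with $d>6$. In [KN1] the two-point estimate is described as the formally stronger of the two properties. They turn out to be equivalent.

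**Theorem 2.** *A lattice satisfies the triangle condition if and only if $d>6$ and there is a positive definite matrix $\Sigma$ such that, as $|x|\to\infty$,*
$$\tau(x)=(1+o(1))\,\frac{\Gamma(d/2-1)}{2\pi^{d/2}\sqrt{\det\Sigma}}\,(x\cdot\Sigma^{-1}x)^{1-d/2}.$$

In particular, **the triangle diagram diverges on every lattice with $2\le d\le6$**. Chayes and Chayes [CC] and Tasaki [T] showed that the mean-field exponents, including the Euclidean ones, cannot all hold when $d<6$. The present statement makes no assumption on Euclidean exponents and includes $d=6$.

The closest result to Theorem 2 is due to Blanc-Renaudie [B]. For $d>6$ he obtains the asymptotics of $\tau$, without a small parameter, from a pointwise bound $\tau_p(x)\le C|x|^{2-d}$ at one $p$ sufficiently close to $p_c$.

We do not verify the triangle condition on any new lattice. In particular, the nearest-neighbor case with $7\le d\le10$ remains conditional.

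### 1.2. Outline of the proof

Let $\mathcal C$ be the cluster of the origin and $\chi(p)=\mathbb E_p|\mathcal C|$. For real $n\ge2$ define $p_n<p_c$ by $\chi(p_n)=n$, and put
$$\tau_n(x)=\mathbf P_{p_n}(0\leftrightarrow x),\qquad \mu_n=\tau_n/n,\qquad g_n(z)=\sum_x\mu_n(x)e^{z\cdot x},\qquad G_n(k)=g_n(ik).$$
Theorem 1 follows from the next two results. From now on the triangle condition is assumed.

**Theorem 3.** *We have $d\ge7$. There is a positive definite matrix $\Sigma$ such that $G_n(k)=(1+\frac n2\,k\cdot\Sigma k)^{-1}+o(1)$ as $n\to\infty$, uniformly in $k\in[-\pi,\pi]^d$. Moreover, with $\langle x\rangle=\max(1,|x|)$,*
$$\tau_n(x)\le C\langle x\rangle^{2-d}e^{-c|x|/\sqrt n}.\tag{1.1}$$

**Theorem 4.** *For every bounded continuous $f:\mathbb R^d\to\mathbb R$ and every integer $j\ge1$, the quantity $n^{1-2j}\,\mathbb E_{p_n}\big[\big(\sum_{x\in\mathcal C}f(x/\sqrt n)\big)^j\big]$ converges as $n\to\infty$.*

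Both rest on a mixing theorem. It says that the cost for a large cluster of avoiding an obstacle near its root hardly depends on what the cluster does far away. With Russo's formula this gives
$$\frac{d}{dn}\big(ng_n(z)\big)=g_n(z)^2+\text{error},$$
and the error is controlled by triangle diagrams alone.

We use this equation twice. For imaginary $z$ we know only that the error tends to zero. This suffices to show that $\mu_n$ lives on scale $n^{1/2+o(1)}$ and to bound $\tau_n$ pointwise. These bounds allow a second use, for complex $z$, in which the error is governed by the contribution of nearby scales to the triangle diagram. The contributions are summable, and this excludes $d\le6$.

Several ideas come from earlier work. Cutting a path at sprinkled edges and comparing it with a random walk appears in [DMPS]. Keeping the interaction between consecutive pieces, and mixing the resulting Markov chain by local modifications, appears in [B]. A related contraction argument is in [CCHS1]. The mixing results of [B, CCHS1] assume pointwise bounds, which here have to be deduced from mixing. Deriving scaling limits from differential equations for moments follows [Hu2]. The passage from mass to range follows the plan of [HP, BH, CCFK].

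### 1.3. Notations and standard facts

Constants $c,C$ are positive and depend on the lattice, and $X\approx Y$ means $cY\le X\le CY$. A dot denotes $d/dn$. The chemical distance is the graph distance in the open subgraph.

We freely use the FKG and BK inequalities, Russo's formula, the exponential tail of $|\mathcal C|$ for $p<p_c$, and the convergence $\tau_n\uparrow\tau$; see [G]. From [AN] we use $G_n\ge0$ and the tree-graph bounds, in particular
$$\mathbb E_{p_n}|\mathcal C|^j\le(2j-3)!!\,n^{2j-1}.\tag{1.2}$$
We need three known consequences of the triangle condition.

- **(T1)** $\nabla(x)\le\nabla(0)$, and $\nabla(x)\to0$ as $|x|\to\infty$ [BA, Ko].
- **(T2)** $\chi'(p)\approx\chi(p)^2$ as $p\uparrow p_c$ [AN, Hu1].
- **(T3)** For $p\le p_c$, in every subgraph of the lattice, a given vertex reaches chemical distance $l$ with probability at most $C/l$. This is deduced in [KN1, §3.2] from the bound $\mathbf P_{p_c}(|\mathcal C|\ge m)\le Cm^{-1/2}$ of [BA, Hu1]. The case $p<p_c$ follows by taking a random subgraph.

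Since $\mu_n\le1/n$, (T1) gives
$$\sum_x\mu_n(x)\nabla(x)\to0.\tag{1.3}$$
By (T2), $p_c-p_n\approx1/n$ and $\frac d{dn}=\kappa_nn^{-2}(1-p)\frac d{dp}$ with $\kappa_n\approx1$. By FKG, Russo's formula and BK,
$$\tau_n(x+\xi)\le C\tau_n(x)\quad(\xi\in N),\qquad 0\le\dot\tau_n\le Cn^{-2}\,\tau_n*\tau_n.\tag{1.4}$$
We use the first inequality to absorb bounded shifts, often without mention. Finally, a $p_c$-open path of length at most $l$ survives thinning to $p_n$ with probability at least $(p_n/p_c)^l$. So for any set $X$,
$$\mathbf P_{p_c}(0\leftrightarrow X\text{ in at most }l\text{ steps})\le e^{Cl/n}\,\mathbf P_{p_n}(0\leftrightarrow X).\tag{1.5}$$

### 1.4. Organization

Chapter 2 derives Theorem 1 from Theorems 3 and 4. Chapter 3 proves the mixing theorem. Chapters 4, 5 and 6 prove Theorems 3, 4 and 2, respectively.

## 2. The arm event: proof of Theorem 1 using Theorems 3 and 4

Let $B_t$ be the chemical ball of radius $t$ about $0$, and $\partial B_t=B_t\setminus B_{t-1}$. For $t\ge1$, the edges touching $B_{t-1}$ determine $B_t$. Given their status, the other edges form a percolation on a subgraph, which we call the *remaining graph*. A geodesic from $0$ through $v\in\partial B_t$ continues as a geodesic of the remaining graph.

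Suppose that some property of the open cluster of $v$ has probability at most $\alpha_v$ in every subgraph. Count the pairs $(t,v)$, with $1\le t\le l$ and $v\in\partial B_t$, for which the property holds in the remaining graph. By (1.5), for $p\le p_c$ the expected count is at most
$$C\sum_v\tau_l(v)\alpha_v.\tag{2.1}$$

Let $a(l,R)$ be the $p_c$-probability that $B_l$ contains a vertex $x$ with $|x|\ge R$.

**Lemma 2.1.** *If $R\ge\sqrt l\ge1$, then $a(l,R)\le Cl^{-1}e^{-cR/\sqrt l}$.*

*Proof.* Let $l\ge4$ be a power of two. Suppose that $B_l$ contains such an $x$ but $B_{l/2}$ does not. A geodesic to $x$ has at least $l/4$ vertices $v$ whose chemical distance to $x$ lies in $[l/4,l/2]$. For each of them, one of two things happens in the remaining graph:

- $|v|\ge R/10$, and $v$ reaches chemical distance $l/4$; or
- $v$ reaches Euclidean distance $0.9R$ in at most $l/2$ steps.

By (2.1), (T3) and (1.1), for every $R>0$,
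$$a(l,R)\le a(l/2,R)+\frac C{l^2}\sum_{|v|\ge R/10}\tau_l(v)+Ca(l/2,0.9R)\le\frac Cl\,e^{-cR/\sqrt l}+Ca(l/2,0.9R).$$
Iterate down to $a(2,R)\le Ce^{-R}$. Each step multiplies $R/\sqrt l$ by $0.9\sqrt2>1.2$, so
$$a(l,R)\le\frac Cl\sum_{j\ge0}C^j\exp\big(-c\,1.2^jR/\sqrt l\big).$$
This proves the claim, after rounding a general $l$ up to a power of two. ∎

**Lemma 2.2.** *For every $\beta>0$,*
$$\lim_{\epsilon\to0}\limsup_{r\to\infty}\sup_{p\le p_c}\ r^2\,\mathbf P_p\big(\mathcal C\not\subset Q_{(1+\beta)r},\ |\mathcal C\setminus Q_r|\le\epsilon r^4\big)=0.$$

*Proof.* We first use an argument of [KN1]. In any subgraph, for large $l$,
$$\mathbf P_p(\partial B_l\ne\emptyset,\ |B_l|\le\epsilon r^4)\le C\epsilon r^4/l^3.\tag{2.2}$$
Indeed, on this event some $t\in[l/3,2l/3]$ satisfies $0<|\partial B_t|\le4\epsilon r^4/l$. By (T3), such a $t$ exists with probability at most $C/l$. Condition on the exploration up to the first one. Some vertex of $\partial B_t$ must reach chemical distance $l/3$ in the remaining graph, and (T3) and a union bound give (2.2).

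Now let $l=\lfloor\alpha r^2\rfloor$. On the event in the lemma, choose $x\in\mathcal C\setminus Q_{(1+\beta)r}$, at chemical distance $D$ from $0$. The cases $D>Kr^2$ and $D\le2l$ have probability at most $C/(Kr^2)$ and $a(2l,r)$.

Otherwise a geodesic to $x$ has at least $l$ vertices $v$ whose chemical distance to $x$ lies in $[l,2l]$. Consider the chemical ball of radius $2l$ about such a $v$ in the remaining graph. It contains $x$. So either it reaches Euclidean distance $\beta r/2$ from $v$, or it avoids $Q_r$ and hence has at most $\epsilon r^4$ vertices. By (2.1) and (2.2), the probability in the lemma is at most
$$\frac C{Kr^2}+a(2l,r)+\frac{CKr^2}{l}\Big(a(2l,\beta r/2)+\frac{\epsilon r^4}{l^3}\Big).$$
Multiply by $r^2$ and apply Lemma 2.1. Then let $r\to\infty$, $\epsilon\to0$, $\alpha\to0$ and $K\to\infty$, in this order. ∎

**Proof of Theorem 1.** Put $\gamma_p(r)=\mathbf P_p(\mathcal C\not\subset Q_r)$ and $\gamma=\gamma_{p_c}$. The probability in the theorem lies between $\gamma(r)$ and $\gamma(r-C)$, so it suffices to treat $\gamma$.

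By (T3) and Lemma 2.1, $\gamma(r)\le Cr^{-2}$. For the lower bound take $n=Kr^2$ with $K$ large. Then $\mathbb E_{p_n}|\mathcal C\setminus Q_r|\ge n/2$ by (1.1), and $\mathbb E_{p_n}|\mathcal C|^2\le n^3$. Hence $\gamma(r)\ge1/(4n)$. Write $0<\gamma_-\le\gamma_+<\infty$ for the lower and upper limits of $r^2\gamma(r)$.

Fix $t,\beta,\epsilon>0$, and let $n=tr^2$ and $p=p_n$. Choose a continuous $f:\mathbb R^d\to[0,1]$, independent of $r$, such that $f(x/\sqrt n)$ vanishes on $Q_r$ and equals $1$ outside $Q_{(1+\beta)r}$. Put $Y=n^{-2}\sum_{x\in\mathcal C}f(x/\sqrt n)$.

By Theorem 4, all moments of the finite measures $ny\,\mathbf P_p(Y\in dy)$ converge. By (1.2), the limits grow slowly enough to determine a measure. So these measures converge weakly.

Take a continuous $\psi:[0,\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ on $[\epsilon/t^2,\infty)$. Then $r^2\mathbb E_p\psi(Y)$ converges, and
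$$\mathbf P_p\big(|\mathcal C\setminus Q_{(1+\beta)r}|\ge\epsilon r^4\big)\le\mathbb E_p\psi(Y)\le\gamma(r).$$
Thus its limit is at most $\gamma_-$. Letting $\epsilon\to0$ and using Lemma 2.2, we get
$$\limsup_{r\to\infty}r^2\gamma_p\big((1+\beta)^2r\big)\le\gamma_-.$$
By (T3) and (1.5), $\gamma(R)\le C/(Kr^2)+e^{CK/t}\gamma_p(R)$ for all $R$ and $K$. Therefore
$$(1+\beta)^{-4}\gamma_+\le C/K+e^{CK/t}\gamma_-.$$
Let $t\to\infty$, then $K\to\infty$, then $\beta\to0$. ∎

## 3. A mixing theorem

### 3.1. Statement of the mixing theorem

Fix $2\le n'\le n$. Let $\omega'$ be percolation with parameter $p_{n'}$. Obtain $\omega$, with parameter $p_n$, by sprinkling edges independently with probability
$$s=\frac{p_n-p_{n'}}{1-p_{n'}}\le\frac C{n'}.$$
Primes refer to $\omega'$, so that $\tau'=\tau_{n'}$ and $\mu'=\mu_{n'}$. For a finite set $A$, let $\mathcal C_A$ be the set of vertices joined to $0$ by an $\omega$-open path avoiding $A$. It is empty if $0\in A$. Define $\mathcal C'_A$ likewise, and put
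$$h(A)=\mathbb E|\mathcal C_A|/n\in[0,1].$$

Fix $M\ge1$ and an even function $\sigma\ge\tau_n$ with $\sigma^{*3}\le M$. Constants in this chapter may depend on $M$, but not otherwise on $\sigma$. Define
$$\delta=\sum_x\mu'(x)\sigma^{*3}(x),\qquad\mathcal D=\mu'*\sigma+\tau_n*(\mu'\sigma^{*3}),\qquad\mathcal D(A)=\sum_{a\in A}\mathcal D(a).$$
Here $\mu'\sigma^{*3}$ is a pointwise product. Note that $\delta\ge1/n'$ and
$$\sum_a\mathcal D(a)\sigma^{*2}(a)\le(1+M)\delta.\tag{3.1}$$

**Definition 3.1.** Let $k\in\mathbb R^d$ and $\epsilon\ge\delta+n'/n$. A complex function $\phi$ on finite sets is *$(k,\epsilon)$-harmonic* if, for all $A$ and $B$:

1. $|\phi(A)|\le M$;
2. $|\phi(A)-\phi(B)|\le M\sum_{b\in A\triangle B}\sigma(b)$;
3. $\Big|\phi(A)-s\,\mathbb E\sum_{u\in\mathcal C'_A}\sum_{u'\sim u}e^{ik\cdot u'}\phi\big((A\cup\mathcal C'_A)-u'\big)\Big|\le\epsilon$.

For $z\in\mathbb C^d$ put $Z_z(X)=\sum_{x\in X}e^{z\cdot x}$ and $\phi_z(A)=\mathbb EZ_z(\mathcal C_A)/n$. Thus $\phi_z(\emptyset)=g_n(z)$ and $\phi_0=h$.

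**Lemma 3.2.** *Let $w(x)=e^{|\operatorname{Re}z\cdot x|}$ and $\zeta=\sum_x\mu'(x)|e^{z\cdot x}-1|$. Suppose that $w\tau_n\le\sigma$, $\sum w\mu_n\le M$ and $\sum w\mu'\le M$. Then $\phi_z$ is $(0,C(\delta+n'/n+\zeta))$-harmonic. If $z=ik$, it is also $(k,C(\delta+n'/n))$-harmonic.*

*Proof.* Property 1 is clear. If $y\in\mathcal C_A\triangle\mathcal C_B$, then $\{0\leftrightarrow b\}\circ\{b\leftrightarrow y\}$ occurs for some $b\in A\triangle B$. Since $w(y)\le w(b)w(y-b)$, BK gives property 2.

For $u\in\mathcal C'_A$ and $u'\sim u$, let $\mathcal C_{uu'}$ be the $\omega$-cluster of $u'$ off $A\cup\mathcal C'_A$ if the edge $uu'$ is sprinkled. Let it be empty otherwise. By considering the last exit of a path from $\mathcal C'_A$,
$$\mathcal C_A=\mathcal C'_A\cup\bigcup_{u,u'}\mathcal C_{uu'}.\tag{3.2}$$
Given $\mathcal C'_A$, the edges avoiding it form a $p_n$-percolation, independent of the sprinkling on its boundary. Hence
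$$\frac1n\,\mathbb E\sum_{u,u'}Z_z(\mathcal C_{uu'})=s\,\mathbb E\sum_{u,u'}e^{z\cdot u'}\phi_z\big((A\cup\mathcal C'_A)-u'\big).$$
The left side differs from $\phi_z(A)$ in two ways. It omits $\mathcal C'_A$, which costs at most $Mn'/n$. It also overcounts vertices that lie in two of the sets $\mathcal C_{uu'}$. Applying the tree-graph bound in $\omega'$ and in $\omega$, this costs at most
$$\frac{Cs^2}n\sum_{c,u_1,u_2,b,y}\tau'(c)\tau'(u_1-c)\tau'(u_2-c)\,\tau_n(b-u_1)\tau_n(b-u_2)\tau_n(y-b)\,w(y).$$
Use $w(y)\le w(c)w(u_1-c)w(b-u_1)w(y-b)$, and sum first over $y$. The result is at most $Cs^2n'\sum_x\tau'(x)\sigma^{*3}(x)\le C\delta$.

This proves the last assertion. Replacing $e^{z\cdot u'}$ by $1$ costs a further $C\zeta$. ∎

**Theorem 5.**

*(a) If $\phi$ is $(0,\epsilon)$-harmonic, then $|\phi(A)-\phi(\emptyset)h(A)|\le C(\epsilon+\mathcal D(A))$ for all $A$.*

*(b) If $\phi$ is $(k,\epsilon)$-harmonic and $k$ has distance at least $k_0>0$ from $2\pi\mathbb Z^d$, then $|\phi(A)|\le C(k_0)(\epsilon+\mathcal D(A))$ for all $A$.*

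### 3.2. Proof of Theorem 5

By property 1, we may assume that $\epsilon$ is smaller than any given constant. Then $n'$ is large. Write $\mathcal E(A)=\epsilon+\mathcal D(A)$.

**Step 1: a transfer operator.** Consider triples $(\omega',u,u')$ with $u\in\mathcal C'$ and $u'\sim u$. Let $\nu$ be $s$ times the product of the law of $\omega'$ and counting measure on such triples. Its mass is $s|N|n'\le C_0$. To each triple attach the set $B=\mathcal C'-u'$, and put $\|f\|_\nu=\int|f(B)|\,d\nu$. The tree-graph bound and (3.1) give
$$\nu(b\in B)\le C(\tau'*\tau')(b),\qquad\|\mathcal E\|_\nu\le C\epsilon.\tag{3.3}$$

Let $\nu_A$ be the restriction of $\nu$ to $\{u\in\mathcal C'_A\}$. We claim that every $(k,\epsilon)$-harmonic $\phi$ satisfies
$$\phi(A)=\int e^{ik\cdot u'}\phi(B)\,d\nu_A+O(\mathcal E(A)).\tag{3.4}$$
To see this we must replace $A\cup\mathcal C'_A$ by $\mathcal C'$ in property 3. By property 2, the vertices of $A$ cost at most $C\sum_{a\in A}(\mu'*\sigma)(a)$.

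Next let $b\in\mathcal C'\setminus\mathcal C'_A$. Take an open path from $0$ to $u$ avoiding $A$, and an open path from $b$ stopped when it first meets the former, at $c$. The second path visits some $a\in A$. So in $\omega'$ we have
$$\{0\leftrightarrow c\}\circ\{c\leftrightarrow u\}\circ\{c\leftrightarrow a\}\circ\{a\leftrightarrow b\}.$$
Apply BK, multiply by $s\,\sigma(b-u')$, and sum over $u,u',b$. These vertices cost at most
$$C\sum_{a\in A}\sum_c\tau_n(c)\,\mu'(a-c)\,\sigma^{*3}(a-c).$$
The two costs add up to at most $C\mathcal D(A)$, which proves (3.4).

**Step 2: good obstacles.** Fix $\eta>0$ with $\eta<1$ and $2C_0\eta\le1/2$. Put
$$H_A(y)=\sum_{a\in A}\tau(a-y),\qquad N_0=N\cup\{0\}.$$
Call $A$ *good* if some lattice path of length at most $K$, avoiding $A$, leads from $0$ to a vertex $v$ with $H_A\le\eta$ on $v+N_0$. Let $\mathcal G$ be the family of good sets.

Let $b(A)$ be the mass of $\nu_A$ if $A$ is bad, and $0$ otherwise. We claim that, for $K=K(\eta)$ large and then $n'$ large,
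$$\|b\|_\nu\le1/4.\tag{3.5}$$
Let $A$ be bad, and let $u\in\mathcal C'_A$ have lattice distance at least $K$ from $0$. Take a simple open path from $0$ to $u$ avoiding $A$. Each of its first $K$ vertices $v$ has $H_A(v)\ge c\eta$, by (1.4). Cutting the path at these vertices, and using BK and (1.5), we get
$$b(A)\le\frac{CK^d}{n'}+\frac C{\eta K}\sum_v\tau_K(v)H_A(v).$$
By (3.3), $\int H_B(v)\,d\nu\le C\nabla(v)$. Thus
$$\|b\|_\nu\le\frac{CK^d}{n'}+\frac C\eta\sum_v\mu_K(v)\nabla(v),$$
and (3.5) follows from (1.3). Fix this $K$. Constants may now depend on $\eta$.

**Step 3: regeneration.** Let $A$ be good, and fix a path and a vertex $v$ as in the definition. Let $\Pi$ consist of the edges of the path together with all edges at $v$. Since $\eta<1$, the vertices of $\Pi$ avoid $A$. Below, $\operatorname{av}_y$ is the average over $y\in v+N_0$.

For such a $y$, start from the measure $s\,\mathbf P\otimes(\text{counting})$ on triples for which $y\leftrightarrow u$ off $A$ in $\omega'$. Let $\nu_{A,y}$ be its image under $\omega'\mapsto\omega'\cup\Pi$. The law of $\omega'\cup\Pi$ is that of $\omega'$ conditioned on $\Pi$ being open. Hence, with $c_1=p_2^{K+|N|}$,
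$$\rho_A:=\nu_A-c_1\operatorname{av}_y\nu_{A,y}\ge0.$$

The cluster of $0$ in $\omega'\cup\Pi$ consists of $\mathcal C'(y)$ and the other $\omega'$-clusters of vertices $x$ of $\Pi$. By property 2 and BK, deleting those other clusters changes $\int e^{ik\cdot u'}\phi(B)\,d\nu_{A,y}$ by at most
$$C\sum_x(\mu'*\sigma*\tau_n)(x-y)\le C\delta.$$
After the deletion, translation invariance turns this integral into $e^{ik\cdot y}\int e^{ik\cdot u'}\phi(B)\,d\nu_{A-y}$. Now use (3.4) for $A$ and for $\emptyset$:
$$\phi(A)=\int e^{ik\cdot u'}\phi\,d\rho_A+c_1\operatorname{av}_ye^{ik\cdot y}\Big(\phi(\emptyset)-\int e^{ik\cdot u'}\phi\,d(\nu-\nu_{A-y})\Big)+O(\mathcal E(A)).\tag{3.6}$$
By BK, the positive measure $\nu-\nu_{A-y}$ has mass at most $C_0H_A(y)\le C_0\eta$.

Define
$$\lambda_A=\rho_A+c_1\operatorname{av}_y(\nu-\nu_{A-y})\ \text{ for good }A,\qquad\lambda_A=\nu_A\ \text{ for bad }A,$$
and put $Sf(A)=\int f(B)\,d\lambda_A$. Since $0\le\lambda_A\le2\nu$, we have $|Sf|\le2\|f\|_\nu$ pointwise. Let $\Lambda(k)=|N_0|^{-1}\big|\sum_{\xi\in N_0}e^{ik\cdot\xi}\big|$. Equations (3.4) and (3.6) give
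$$|\phi|\le S|\phi|+c_1\Lambda(k)|\phi(\emptyset)|\mathbf 1_{\mathcal G}+C\mathcal E.\tag{3.7}$$
They also apply to $h$, by Lemma 3.2 with $z=0$. Using $0\le h\le1=h(\emptyset)$, we obtain
$$h\ge Sh+c_1(1-2C_0\eta)\mathbf 1_{\mathcal G}-C\mathcal E.\tag{3.8}$$

**Step 4: contraction.** We claim that for bounded $f\ge0$,
$$f\le Sf+C\mathcal E\quad\Longrightarrow\quad f\le C'\mathcal E.\tag{3.9}$$
Apply $S^j$ to (3.8) and sum over $j$. For every $L$,
$$\sum_{j\le L}\|S^j\mathbf 1_{\mathcal G}\|_\nu\le C+C^{L+1}\epsilon.$$
Also $S1\le C\mathbf 1_{\mathcal G}+b$, and $Sb\le1/2$ by (3.5). Hence $S^{j+2}1\le CS^{j+1}\mathbf 1_{\mathcal G}+\frac12S^j1$. Summing gives
$$\sum_{j\le L}\|S^j1\|_\nu\le C_1+C^{L+1}\epsilon,$$
with $C_1$ independent of $L$.

Take $L=\lceil4(C_1+1)\rceil$, and assume that $C^{L+1}\epsilon\le1$. Then $\|S^j1\|_\nu\le1/4$ for some $j\le L$. Since $S^{j+1}f\le2\|f\|_\nu S^j1$, iterating the hypothesis of (3.9) $j+1$ times gives $\|f\|_\nu\le\frac12\|f\|_\nu+C\epsilon$. So $\|f\|_\nu\le C\epsilon$, and $f\le2\|f\|_\nu+C\mathcal E\le C'\mathcal E$.

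**Step 5: conclusion.** For (a), the function $\phi-\phi(\emptyset)h$ is $(0,C\epsilon)$-harmonic, with a larger $M$, and it vanishes at $\emptyset$. Apply (3.7) to it, and then (3.9).

For (b), since $N$ generates $\mathbb Z^d$, we have $\Lambda(k)\le1-\beta$ for some $\beta=\beta(k_0)>0$. Choose $\eta$ with $2C_0\eta\le\beta/2$, and put
$$\theta=|\phi(\emptyset)|\,\frac{1-\beta}{1-\beta/2}.$$
By (3.7) and (3.8), $f=(|\phi|-\theta h)^+$ satisfies the hypothesis of (3.9). Hence $|\phi|\le\theta h+C\mathcal E$. At $A=\emptyset$ this gives $|\phi(\emptyset)|\le C\epsilon$. So $\theta\le C\epsilon$, and (b) follows. ∎

### 3.3. Two adjacent clusters

Let $F$ be a function of finite sets with $F(\emptyset)=0$. Call $F$ *$\epsilon$-admissible* if $\phi_F(A)=\mathbb EF(\mathcal C_A)$ is $(0,\epsilon)$-harmonic and
$$\mathbb E|F(\mathcal C)|\le M,\qquad\mathbb E\big[|F(\mathcal C)|;\,a\in\mathcal C\big]\le M\sigma^{*2}(a)\quad\text{for all }a.$$
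For $\xi\in N$ put
$$\Xi_\xi(F_1,F_2)=\mathbb E\big[F_1(\mathcal C(0))\,F_2(\mathcal C(\xi)-\xi);\ 0\not\leftrightarrow\xi\big].$$

**Corollary 3.3.** *If $F_1$ and $F_2$ are $\epsilon$-admissible, then*
$$\kappa_n\sum_{\xi\in N}\Xi_\xi(F_1,F_2)=\mathbb EF_1(\mathcal C)\,\mathbb EF_2(\mathcal C)+O(\epsilon).$$

*Proof.* Let $F_0(X)=|X|/n$, which is $C\epsilon$-admissible. Conditioning on $\mathcal C(0)$ gives $\Xi_\xi(F_1,F_2)=\mathbb E[F_1(\mathcal C)\phi_{F_2}(\mathcal C-\xi)]$. By Theorem 5(a) and (3.1),
$$\Xi_\xi(F_1,F_2)=\mathbb EF_2(\mathcal C)\,\Xi_\xi(F_1,F_0)+O(\epsilon).$$
Now use $\Xi_\xi(F_1,F_0)=\Xi_{-\xi}(F_0,F_1)$ and repeat the argument for $F_1$. Finally, Russo's formula for $\chi$ reads $\kappa_n\sum_\xi\Xi_\xi(F_0,F_0)=1$. ∎

**Corollary 3.4.** *Under the hypotheses of Lemma 3.2,*
$$\Big|\sum_x\dot\tau_n(x)e^{z\cdot x}-g_n(z)^2\Big|\le C(\delta+n'/n+\zeta).$$

*Proof.* By Russo's formula and translation invariance, the sum equals
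$$\kappa_n\sum_{\xi\in N}e^{z\cdot\xi}\,\Xi_\xi(Z_{-z}/n,\,Z_z/n).$$
The functions $Z_{\pm z}/n$ are $C(\delta+n'/n+\zeta)$-admissible, by Lemma 3.2 and the tree-graph bound. Both have mean $g_n(z)$.

It remains to remove $e^{z\cdot\xi}$. We have $\sum_x\mu'(x)|e^{z\cdot x}|\ge1$ by symmetry. So (1.4) gives
$$|e^{z\cdot\xi}-1|\le\sum_x\mu'(x)\,|e^{z\cdot(x+\xi)}-e^{z\cdot x}|\le C\zeta.\qquad∎$$

## 4. Diffusivity and the dimension: proof of Theorem 3

Define
$$\|k\|_n^2=\sum_x\mu_n(x)(k\cdot x)^2.$$
By (1.4), $\|k\|_n\ge c|k|$. Let $|x|_n$ be the dual norm, and let $V_n$ be the square root of the determinant of the form $\|\cdot\|_n^2$. In this chapter, arguments of $G_n$ lie in $[-\pi,\pi]^d$.

### 4.1. Regular variation

Apply Chapter 3 with $\sigma=\tau$ and $z=ik$. By (1.3), $\delta$ is as small as we wish if $n'$ is a large constant. Corollary 3.4 and Theorem 5(b) give
$$n\dot G_n(k)=G_n(k)^2-G_n(k)+o(1)\quad\text{as }n\to\infty,\ k\to0,\tag{4.1}$$
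$$\sup_{|k|\ge k_0}G_n(k)\to0\quad\text{for each }k_0>0.\tag{4.2}$$
Define $\Phi_m$ on $[0,1]$ by $1/\Phi_m(t)-1=m(1/t-1)$, with $\Phi_m(0)=0$. This is the flow of (4.1) without its error. Gronwall's inequality for small $k$, and (4.2) for the other $k$, give
$$G_{mn}(k)=\Phi_m(G_n(k))+o(1),\tag{4.3}$$
uniformly in $k$ and in bounded $m\ge1$.

The next lemma uses the finite range of the lattice to rule out heavy tails.

**Lemma 4.1.** *If $\|k\|_n\le c$, then $\sum_x\mu_n(x)e^{|k\cdot x|}\le2$. Consequently $\sum_x\mu_n(x)e^{c|x|_n}\le C$.*

*Proof.* The second statement follows from the first by Hölder's inequality, using an orthonormal basis for $\|\cdot\|_n$.

For the first, fix a unit vector $\theta$. All estimates will be uniform in $\theta$. Let $L_n$ be the least $L\ge1$ with $\sum\mu_n(x)e^{|\theta\cdot x|/L}\le2$. It is bounded when $n$ is bounded. We must show that $L_n\le C\|\theta\|_n$.

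Let $m=4j^2$ with $j$ a large integer, and let $\eta=c_2/m$ with $c_2$ a small constant. Let $r_n$ be the least $r>0$ with $1-G_n(r\theta)=\eta$. By (4.2) it exists and is at most $1$ for large $n$. Since $1-\cos jt\le j^2(1-\cos t)$, we have $1-G_n(r_n\theta/j)\ge\eta/j^2$. By (4.3), for large $n$,
$$r_{mn}\le r_n/j.\tag{4.4}$$
The truncation inequality for characteristic functions also gives
$$\mu_n(|\theta\cdot x|>2/r_n)\le2\eta.\tag{4.5}$$

Use the coupling of Chapter 3 with $n'=n/m$. Let $R\ge\max(4/r_n,2L_{n'})$ and $X=\{x:|\theta\cdot x|\le R\}$. On a simple open path from $0$ to $x$, mark $0$ and every vertex entered through an $\omega'$-closed edge. If all marks lie in $X$, cut the path at the last mark. Otherwise cut it at the first mark outside $X$ and at the preceding mark. BK gives
$$\tau_n\le a*\tau'+q*\tau_n,\qquad a=\mathbf 1_X(\mathbf 1_{\{0\}}+Cm\mu_n),\qquad q=C\,\mathbf 1_{X^c}(a*\mu').\tag{4.6}$$

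Let $w(x)=e^{|\theta\cdot x|/R}$, so that $w\le e$ on $X$. With constants independent of $m$, we have $\sum w\,(a*\tau')\le Cn$. If $y+y'\notin X$, then $|\theta\cdot y|$ or $|\theta\cdot y'|$ exceeds $R/2$. Hence, by (4.5),
$$\sum wq\le Cm\big(\eta+e^{-R/(4L_{n'})}\big).$$
This is at most $1/2$ if $c_2$ is small and $R=4/r_n+C(\log m)L_{n'}$.

Iterate (4.6). The remainder $q^{*i}*\tau_n$ tends to zero pointwise, so $\sum w\tau_n\le Cn$. By Jensen's inequality, $L_n\le CR$. With (4.4), for large $n$ we obtain
$$L_nr_n\le C+\frac{C\log m}{j}\,L_{n/m}\,r_{n/m},$$
where $C$ does not depend on $m$. Fix $j$ so that the coefficient is at most $1/2$. Then $L_nr_n$ is bounded. Finally, $\eta=1-G_n(r_n\theta)\le\frac12r_n^2\|\theta\|_n^2$, so $1/r_n\le C\|\theta\|_n$. ∎

**Lemma 4.2.** *For each $\epsilon>0$, and all $m\ge1$, $n\ge2$ and $k\ne0$,*
$$C_\epsilon^{-1}m^{1/2-\epsilon}\le\frac{\|k\|_{mn}}{\|k\|_n}\le C_\epsilon m^{1/2+\epsilon}.\tag{4.7}$$
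*Moreover, $G_n(k)=(1+\frac12\|k\|_n^2)^{-1}+o(1)$ uniformly in $k$.*

*Proof.* By Lemma 4.1, for small $\|k\|_n$,
$$1/G_n(k)-1=\tfrac12\|k\|_n^2+O(\|k\|_n^4).\tag{4.8}$$
For $m$ in a bounded range, scale $k$ so that $\max(\|k\|_n,\|k\|_{mn})$ equals a small number $t$. Then (4.3) gives $\|k\|_{mn}^2=m\|k\|_n^2+O(t^4)+o(1)$. Since $t$ is arbitrary, $\|k\|_{mn}^2/\|k\|_n^2\to m$ uniformly in $k$. Multiplying over dyadic scales gives (4.7).

If $\|k\|_n\le R$, apply (4.8) at $n/m$, then (4.3), and let $m\to\infty$ after $n\to\infty$. This proves the last assertion in that range.

It remains to show, for $\alpha\in(0,1/2)$, that $G_n(k)\le\alpha$ when $\|k\|_n\ge R$ and $R,n$ are large. Choose $R$ with $(1+R^2/2)^{-1}<\alpha$. Then choose $n_0$ and $k_0$ so that, for $l\ge n_0$ and $|k|\le k_0$:

- $G_l(k)<\alpha$ whenever $\|k\|_l=R$;
- the error in (4.1) at $l$ is less than $\alpha(1-\alpha)$;
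- $\|k\|_{n_0}<R$.

If $|k|\le k_0$, $n\ge n_0$ and $\|k\|_n\ge R$, then $\|k\|_l=R$ for some $l\in[n_0,n]$. After time $l$, (4.1) prevents $G$ from crossing the level $\alpha$ upward. The case $|k|>k_0$ is (4.2). ∎

### 4.2. A pointwise bound

For the rest of this chapter, sums over $l$ run over $2,4,8,\dots$.

**Lemma 4.3.** $\displaystyle\tau_n(x)\le C\sum_{l\le n}l\,V_l^{-1}e^{-c|x|_l}$.

*Proof.* Let $J=d+2$ and $I(n)=\tau_n^{*J}(0)=n^J\int G_n^J$, where the integral is with respect to normalized measure on the torus. By (1.4),
$$\dot I(n)\le C_2\,n^{J-1}\int G_n^{J+1}.$$
By Lemma 4.2, the set $\{G_n>1/C_2\}$ has measure at most $C/V_n$. Therefore $\dot I\le I/n+Cn^{J-1}/V_n$. Since $V_n\le C(n/t)^dV_t$ for $2\le t\le n$,
$$\frac{I(n)}n\le C+C\int_2^n\frac{t^{J-2}}{V_t}\,dt\le\frac{Cn^{J-1}}{V_n}.$$
As $G_n\ge0$, we have $\tau_n^{*J}\le I(n)$ everywhere. In the convolution $\tau_n^{*J}*\tau_n^{*J}(x)$, one of the two displacements has norm at least $|x|_n/2$. So Lemma 4.1 gives
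$$\tau_n^{*2J}(x)\le Cn^{2J}V_n^{-1}e^{-c|x|_n}.\tag{4.9}$$

Now consider the length of a geodesic from $0$ to $x$. Bounded lengths are covered by the term $l=2$, and bounded $n$ by Lemma 4.1.

If the length lies in $[l,2l)$, with $4J\le l\le n$, there are at least $cl^{2J-1}$ ways to cut the geodesic into $2J$ pieces. By BK and (1.5), this case has probability at most $Cl^{1-2J}\tau_l^{*2J}(x)$. In the same way, lengths at least $n$ have probability at most $Cn^{1-2J}\tau_n^{*2J}(x)$. Apply (4.9) and (4.7). ∎

### 4.3. Summing the errors

Put $\Delta_l=l^3/V_l$.

**Lemma 4.4.** $\sum_l\Delta_l<\infty$.

*Proof.* The function $f=\tau_{2l}-\tau_l$ is even and nonnegative. Hence
$$\tau_{2l}^{*3}(0)-\tau_l^{*3}(0)\ge(f*f*\tau_l)(0)=\int(2lG_{2l}-lG_l)^2\,lG_l.$$
The integrand is nonnegative. It is at least $cl^3$ on $\{\|k\|_l\le c\}$, a set of measure at least $c/V_l$. So the left side is at least $c\Delta_l$. The left sides telescope to at most $\nabla(0)$. ∎

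**Proof of Theorem 3.** Let $c_0$ be small, and suppose that $\|\operatorname{Re}z\|_n,\|\operatorname{Im}z\|_n\le c_0$. We apply Corollary 3.4 with
$$\sigma(x)=e^{c_0|x|_n}\tau_n(x).$$
By (4.7), $|x|_n\le C|x|_l$ for $l\le n$. So Lemma 4.3 gives $\sigma\le C\sum_{l\le n}l\,q_l$, where $q_l(x)=V_l^{-1}e^{-c|x|_l}$.

Each $q_l$ has sum at most $C$ and supremum at most $V_l^{-1}$. In a convolution of such functions, bound the factor of largest index by its supremum and sum the others. This gives
$$\sigma^{*3}\le C\sum_l\Delta_l\le C,\qquad\delta\le C\sum_{l\le n}\min(1,l/n')\,\Delta_l.$$
The remaining hypotheses follow from Lemma 4.1 and (4.7), which also give $\zeta\le C(n'/n)^{1/3}$.

For $2^j\le n\le2^{j+1}$ with $j$ large, choose $n'=2^j/j^6$. The error in Corollary 3.4 is then at most $C\epsilon_j$, where
$$\epsilon_j=j^{-2}+\sum_{i\le j+1}\min(1,2^{i-j}j^6)\,\Delta_{2^i}.$$
The expression bounded in that corollary is analytic in $z$. Apply Cauchy's estimate to its second derivative at $0$, along a real direction $k$. We get
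$$\Big|\frac d{dn}\big(n\|k\|_n^2\big)-2\|k\|_n^2\Big|\le C\epsilon_j\|k\|_n^2,$$
or equivalently
$$\Big|\frac d{dn}\log\frac{\|k\|_n^2}n\Big|\le\frac{C\epsilon_j}n.\tag{4.10}$$

Exchanging the order of summation and using Lemma 4.4,
$$\sum_{j\le J}\epsilon_j\le C+C\sum_{i\le J+1}\Delta_{2^i}\log(i+1)=o(\log J)\quad\text{as }J\to\infty.$$
By (4.10), $V_{2^J}=2^{Jd/2}J^{o(1)}$, and so
$$\Delta_{2^J}=2^{J(6-d)/2}J^{o(1)}.$$
If $d\le6$, this contradicts Lemma 4.4. Hence $d\ge7$.

Now $\Delta_{2^J}$ decays geometrically, so $\sum\epsilon_j<\infty$. By (4.10), $\|k\|_n^2/n$ converges to a positive definite form $k\cdot\Sigma k$. Lemma 4.2 gives the asserted limit of $G_n$. Lemma 4.3 becomes
$$\tau_n(x)\le C\sum_{l\le n}l^{1-d/2}e^{-c|x|/\sqrt l},$$
which implies (1.1). ∎

## 5. Higher moments: proof of Theorem 4

In this chapter and the next we use the elementary bounds [HHS, Proposition 1.7]
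$$\langle\cdot\rangle^{-a}*\langle\cdot\rangle^{-b}\le\begin{cases}C\langle\cdot\rangle^{-b},&a>d,\ a\ge b>0,\\ C\langle\cdot\rangle^{d-a-b},&a,b<d<a+b.\end{cases}$$

Apply Chapter 3 with $\sigma(x)=C\langle x\rangle^{2-d}$ and $n'=\sqrt n$. Since $d\ge7$, we have $\sigma^{*3}\le C\langle x\rangle^{-1}$, and (1.1) gives $\delta\le Cn^{-1/4}$. It also gives $\mu_n*\sigma\le C\sigma$, as one sees by splitting the sum $\sum_y\mu_n(y)\sigma(x-y)$ at $|x-y|=|x|/2$.

Constants in this chapter may depend on $j$ and $R$.

**Lemma 5.1.** *If $|k_1|,\dots,|k_j|\le R/\sqrt n$, then $F=n^{1-2j}\prod_{a=1}^jZ_{ik_a}$ is $Cn^{-1/4}$-admissible.*

*Proof.* We need three tree-graph bounds:
$$\sum_y\mathbb E\big[|\mathcal C|^{j-1};\{0\leftrightarrow b\}\circ\{b\leftrightarrow y\}\big]\le C\sum_{i=1}^jn^{2j-i}\tau_n^{*i}(b)\le Cn^{2j-1}\sigma(b),\tag{5.1}$$
$$\mathbb E\big[|\mathcal C|^j;\,b\in\mathcal C\big]\le C\sum_{i=2}^{j+1}n^{2j+1-i}\tau_n^{*i}(b)\le Cn^{2j-1}\sigma^{*2}(b),\tag{5.2}$$
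$$\mathbb E\big[|\mathcal C'|\,|\mathcal C|^{j-1}\big]\le Cn'n^{2j-2}.\tag{5.3}$$
To prove them, start from the prescribed open paths. Attach the remaining points one at a time, each by a path stopped when it meets those already chosen. Each attachment subdivides one line and adds another. Apply BK, and sum freely over the lines that are not between $0$ and $b$. In (5.3), the initial path is $\omega'$-open, so at least one line contributes $n'$ instead of $n$.

The moment conditions and property 1 of Definition 3.1 follow from (1.2) and (5.2). Property 2 follows from (5.1), because
$$|F(\mathcal C_A)-F(\mathcal C_B)|\le jn^{1-2j}\,|\mathcal C_A\triangle\mathcal C_B|\,|\mathcal C|^{j-1}.$$

For property 3, expand $F$ as a sum over $j$-tuples, and use (3.2) to compare $F(\mathcal C_A)$ with $\sum_{u,u'}F(\mathcal C_{uu'})$. There are three sources of error.

- The tuple meets $\mathcal C'_A$. By (5.3), this costs $Cn'/n$.
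- The tuple lies in a set $\mathcal C_{uu'}$ that arises from two different edges. By (5.2), this costs $Cs^2n'\sum_x(\tau'*\tau')(x)\sigma^{*2}(x)\le C\delta$.
- The tuple is divided among $q\ge2$ distinct sets $\mathcal C_{uu'}$. By BK and (1.2), this costs $Cn^{1-2j}s^q(n')^{2q-1}n^{2j-q}\le Cn'/n$.

We obtain property 3 with $k=\sum k_a$. Removing the phase costs $C\sum_x\mu'(x)|k||x|\le Cn^{-1/4}$. ∎

**Proof of Theorem 4.** For $\mathbf k=(k_1,\dots,k_j)$ put
$$W_n(\mathbf k)=\mathbb E_{p_n}\prod_{a=1}^jZ_{ik_a}(\mathcal C),\qquad k_0=-\sum_{a=1}^jk_a.$$
By translation invariance, $W_n$ is a symmetric function of $k_0,\dots,k_j$. We show by induction on $j$ that $n^{1-2j}W_n(\mathbf k/\sqrt n)$ converges for each fixed $\mathbf k$. For $j=1$ this is Theorem 3.

Let $j\ge2$ and $|k_a|\le R/\sqrt n$. Opening an edge $uu'$ adds the cluster of $u'$ to that of $0$. Expand the product according to the nonempty set $I\subset\{1,\dots,j\}$ of factors that use the added cluster. Translate $u$ to the origin. Summing over the old position of the origin then produces a factor $Z_{ik_0}$. Russo's formula thus reads
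$$n^2\dot W_n(\mathbf k)=\kappa_n\sum_{I\ne\emptyset}\sum_{\xi\in N}e^{i\sum_{a\in I}k_a\cdot\xi}\ \Xi_\xi\Big(Z_{ik_0}\prod_{a\notin I}Z_{ik_a},\ \prod_{a\in I}Z_{ik_a}\Big).$$
The phases are $1+O(n^{-1/2})$. By Lemma 5.1 and Corollary 3.3,
$$n^2\dot W_n(\mathbf k)=\sum_{I\ne\emptyset}W_n(k_0,\mathbf k_{I^c})\,W_n(\mathbf k_I)+O(n^{2j-1/4}).$$
By symmetry, the terms with $|I|\in\{1,j\}$ add up to $nW_n(\mathbf k)\sum_{a=0}^jG_n(k_a)$.

For large $n$ we have $G_n(k_a)\ge c$ by Theorem 3. Corollary 3.4 then gives
$$\frac d{dn}\log\big(nG_n(k_a)\big)=\frac{G_n(k_a)}n+O(n^{-5/4}).$$
Hence $U_n=W_n/\prod_{a=0}^j\big(nG_n(k_a)\big)$ satisfies $U_n=O(n^{j-2})$ and
$$\dot U_n(\mathbf k)=\frac{\sum_{2\le|I|\le j-1}W_n(k_0,\mathbf k_{I^c})\,W_n(\mathbf k_I)}{n^2\prod_{a=0}^j\big(nG_n(k_a)\big)}+O(n^{j-3-1/4}).\tag{5.4}$$
For fixed $\mathbf k$, this equation applies to $U_l(\mathbf k/\sqrt n)$ for all $l$ between a large constant $l_0$ and $n$.

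If $j=2$, the sum in (5.4) is empty. So $U_n(\mathbf 0)$ converges, and
$$U_n(\mathbf k/\sqrt n)=U_{l_0}(\mathbf k/\sqrt n)+O(l_0^{-1/4}).$$
Letting $n\to\infty$ and then $l_0\to\infty$ shows that $U_n(\mathbf k/\sqrt n)$ has the same limit.

If $j\ge3$, integrate (5.4) from $l_0$ to $n$, divide by $n^{j-2}$, and substitute $l=tn$. The initial value and the error vanish in the limit. The integrand involves only smaller values of $j$ and is bounded by $Ct^{j-3}$. Dominated convergence completes the induction.

We have shown that the Fourier transforms of the measures
$$n^{1-2j}\sum_{y_1,\dots,y_j}\mathbf P_{p_n}(y_1,\dots,y_j\in\mathcal C)\,\delta_{(y_1,\dots,y_j)/\sqrt n}$$
converge. These measures have bounded mass by (1.2). They are tight by (1.1) and the first inequality in (5.2), used with $j-1$ in place of $j$ when $j\ge2$. So they converge weakly. Integrating $f(y_1)\cdots f(y_j)$ proves the theorem. ∎

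## 6. The two-point function: proof of Theorem 2

If $d>6$ and $\tau\le C\langle x\rangle^{2-d}$, the convolution bounds give $\nabla(0)<\infty$. For the converse we must turn the weak convergence in Theorem 3 into pointwise convergence.

Write $Df(x)=f(x+y)-f(x)$. In the next lemma and its proof, $o(\cdot)$ refers to the limit $n\to\infty$, $|y|/\sqrt n\to0$, with all other parameters fixed.

**Lemma 6.1.** *For each $\beta>0$, $D\tau_n(x)=o(n^{1-d/2})$ uniformly in $|x|\ge\beta\sqrt n$.*

*Proof.* Put $\tau_n^A(x)=\mathbf P_{p_n}(x\in\mathcal C_A)$. We estimate $D\tau_n^A$ first in Fourier space, then in $\ell^1$, and finally pointwise.

**The Fourier bound.** Apply Theorem 5 as in §4.1. For fixed $A$, (3.1) gives $\mathcal D(A)\le C_A\delta$. Hence $|\phi_{ik}(A)|\le G_n(k)+o(1)$ uniformly in $k$. The operator $D$ multiplies Fourier transforms by a factor of modulus at most $\min(2,|k||y|)$. So Theorem 3 gives
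$$\sup_k\big|\widehat{D\tau_n^A}(k)\big|=o(n).\tag{6.1}$$

**A decomposition.** By Russo's formula,
$$\dot\tau_n^A(x)=\kappa_nn^{-2}\,\mathbb E\sum_{u\in\mathcal C_A}\sum_{u'\sim u}\tau_n^{(A\cup\mathcal C_A)-u'}(x-u').$$
Replace the obstacle in each term by its intersection $B$ with $Q_R$. This gives
$$\dot\tau_n^A=\kappa_nn^{-2}\Big(\sum_{B\subset Q_R}\rho_B*\tau_n^B-E_R\Big),\qquad0\le\rho_B\le C\tau_n.\tag{6.2}$$
The error comes from paths that visit a discarded vertex. By BK and the tree-graph bound,
$$0\le E_R\le C\,\tau_n*\Theta_R*\tau_n+C\sum_{a\in A}\tau_n(\cdot-a),\qquad\Theta_R(x)=\tau(x)\sum_{v\notin Q_R}\tau(v)\tau(x-v).$$
Since $d\ge7$,
$$\Theta_R(x)\le C\langle x\rangle^{2-d}\max(\langle x\rangle,R)^{4-d}\le CR^{-1/2}\langle x\rangle^{-d-1/2}.$$
Therefore $\|E_R\|_1\le CR^{-1/2}n^2+C_An$. When $A=\emptyset$, we also have $E_R(x)\le CR^{-1/2}\langle x\rangle^{4-d}$.

Split $\rho_B=\rho_1+\rho_2$, where $\rho_1$ is its restriction to $|x|\le\alpha\sqrt n$. By (1.1), for large $n$,
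$$\|\rho_1\|_1\le C\alpha^2n,\qquad\|\rho_2\|_\infty\le C_\alpha n^{1-d/2},\qquad\|\rho_2\|_2\le C_\alpha n^{1-d/4}.$$

**The $\ell^1$ bound.** We have $\|\rho_1*D\tau_n^B\|_1\le C\alpha^2n^2$. By Plancherel's identity and (6.1), $\|\rho_2*D\tau_n^B\|_2=o(n^{2-d/4})$. So the $\ell^1$ norm of $\rho_2*D\tau_n^B$ on $\{|x|\le\sqrt n/\alpha\}$ is $o(n^2)$. Outside this ball it is at most $Ce^{-c/\alpha}n^2$, by (1.1).

Letting $\alpha\to0$ and then $R\to\infty$ in (6.2), we obtain $\|D\dot\tau_n^A\|_1=o(1)$. Integrate from $n/m$ to $n$, use $\|\tau^A_{n/m}\|_1\le n/m$, and let $m\to\infty$. For every fixed $A$ this gives
$$\|D\tau_n^A\|_1=o(n).\tag{6.3}$$

**The pointwise bound.** Take $A=\emptyset$, $|x|\ge\beta\sqrt n$ and $\alpha<\beta/4$. By (1.1) for $\rho_1$ and (6.3) for $\rho_2$,
$$|\rho_B*D\tau_n^B(x)|\le C_\beta\,\alpha^2n^{2-d/2}+o(n^{2-d/2}).$$
Letting $\alpha\to0$ and then $R\to\infty$ in (6.2) gives $D\dot\tau_n(x)=o(n^{-d/2})$. Again integrate from $n/m$ to $n$. By (1.1), the initial term is at most $C_\beta n^{1-d/2}e^{-c\beta\sqrt m}$. Let $m\to\infty$. ∎

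**Proof of Theorem 2.** Let $P_t$ be the centered Gaussian density with covariance $t\Sigma$. By Theorem 3, the measure $\mu_n$, rescaled by $\sqrt n$, converges weakly to the law with density
$$f(x)=\int_0^\infty e^{-t}P_t(x)\,dt.$$
This density is continuous away from $0$. Averaging over small macroscopic balls and using Lemma 6.1, we get
$$n^{d/2-1}\tau_n(x)-f(x/\sqrt n)\to0,$$
uniformly when $|x|/\sqrt n$ stays in a compact subset of $(0,\infty)$. By (1.4) and (1.1),
$$0\le\tau(x)-\tau_n(x)\le C\,(\tau*\tau)(x)\int_n^\infty l^{-2}\,dl\le\frac{C|x|^{4-d}}n.$$
Take $n=K|x|^2$, and put $\hat x=x/|x|$. By Gaussian scaling, as $|x|\to\infty$,
$$|x|^{d-2}\tau(x)=\int_0^\infty e^{-t/K}P_t(\hat x)\,dt+o(1)+O(1/K).$$
As $K\to\infty$, the integral converges, uniformly in $\hat x$, to
$$\int_0^\infty P_t(\hat x)\,dt=\frac{\Gamma(d/2-1)}{2\pi^{d/2}\sqrt{\det\Sigma}}\,(\hat x\cdot\Sigma^{-1}\hat x)^{1-d/2}.\qquad∎$$

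## References

[AN] M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, *J. Stat. Phys.* 36 (1984), 107–143.

[ASS] A. Asselah, B. Schapira and P. Sousi, Capacity in high dimensional percolation, arXiv:2509.21253.

[BA] D. J. Barsky and M. Aizenman, Percolation critical exponents under the triangle condition, *Ann. Probab.* 19 (1991), 1520–1536.

[B] A. Blanc-Renaudie, Markovian renormalisation for percolation in high-dimension: Semi-decidability of mean field behavior, arXiv:2609.20764.

[BH] A. Blanc-Renaudie and T. Hutchcroft, Super-Brownian limits and the $k$-point function for high-dimensional percolation, arXiv:2607.22387.

[CCFK] M. Cabezas, D. Croydon, A. Fribergh and N. Kawamoto, Range convergence and sharp one-arm asymptotics for the critical percolation cluster in high dimensions, arXiv:2607.24561.

[CCHS1] S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe, Robust construction of the incipient infinite cluster in high dimensional critical percolation, arXiv:2502.10882.

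[CCHS2] S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe, Convergence of $k$-point functions in high dimensional percolation, arXiv:2604.08462.

[CC] J. T. Chayes and L. Chayes, On the upper critical dimension of Bernoulli percolation, *Comm. Math. Phys.* 113 (1987), 27–48.

[DMPS] H. Duminil-Copin, A. Markar, R. Panis and G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.

[EGPS] D. van Engelenburg, C. Garban, R. Panis and F. Severo, One-arm exponents of high-dimensional percolation revisited, arXiv:2510.21595.

[FH] R. Fitzner and R. van der Hofstad, Mean-field behavior for nearest-neighbor percolation in $d>10$, arXiv:1506.07977.

[G] G. Grimmett, *Percolation*, second edition, Springer, 1999.

[Ha] T. Hara, Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals, *Ann. Probab.* 36 (2008), 530–593.

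[HHS] T. Hara, R. van der Hofstad and G. Slade, Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models, *Ann. Probab.* 31 (2003), 349–408.

[HS] T. Hara and G. Slade, Mean-field critical behaviour for percolation in high dimensions, *Comm. Math. Phys.* 128 (1990), 333–391.

[HP] M. Holmes and E. Perkins, On the range of lattice models in high dimensions, *Probab. Theory Related Fields* 176 (2020).

[Hu1] T. Hutchcroft, On the derivation of mean-field percolation critical exponents from the triangle condition, arXiv:2106.06400.

[Hu2] T. Hutchcroft, Critical long-range percolation I: High effective dimension, preprint, 2025.

[Ko] G. Kozma, The triangle and the open triangle, arXiv:0907.1959.

[KN1] G. Kozma and A. Nachmias, The Alexander–Orbach conjecture holds in high dimensions, *Invent. Math.* 178 (2009), 635–654.

[KN2] G. Kozma and A. Nachmias, Arm exponents in high dimensional percolation, arXiv:0911.0871.

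[PS] R. Panis and B. Schapira, On reversing the Simon–Lieb inequality in high-dimensional percolation, arXiv:2605.30299.

[T] H. Tasaki, Hyperscaling inequalities for percolation, *Comm. Math. Phys.* 113 (1987), 49–65.
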